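\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\MM}{\mathcal M}
\newcommand{\KK}{\mathcal K}
\newcommand{\HH}{\mathcal H}
\newcommand{\RR}{\mathcal R}
\newcommand{\db}{\bar\partial}
\newcommand{\sm}{\setminus}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\Om}{\Omega}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\md}{mod}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\area}{area}

\begin{document}

\title[Primitive renormalization and typical parameters]{Primitive renormalization and\\ typical parameters of the Multibrot set}
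\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Avila, Lyubich and Shen proved that in the family $f_c:z\mapsto z^d+c$, Lebesgue almost every non-hyperbolic complex parameter is infinitely renormalizable. We prove that, in addition, the moduli of its primitive renormalizations tend to zero. Thus the parameters with {\it a priori} bounds on infinitely many primitive levels, of arbitrary combinatorics, form a set of zero area. The proof rests on a transversality estimate that needs geometric control on a single renormalization level.
\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

Our subject is the behavior of area-typical maps in the family
$$
f_c:z\mapsto z^d+c,\qquad c\in\C,
$$
where $d\ge2$ is fixed. Let $\MM=\MM_d$ be the Multibrot set, that is, the connectedness locus of this family. Its boundary is expected to have zero area (see \cite{D} for $d=2$), even though $\partial\MM_2$ has Hausdorff dimension two \cite{S2}. The basic result in this direction is due to Shishikura \cite{S1} for $d=2$, and to Avila, Lyubich and Shen in general.

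\begin{thmA}[{\cite[Theorem 1.2]{ALS}}]
For almost every $c\in\C$, the map $f_c$ is hyperbolic or infinitely renormalizable.
\end{thmA}

On the real line, the infinitely renormalizable parameters are known to have zero length \cite{L4,AL}. In the plane their area is unknown. We discard those that return infinitely often to a compact set of primitive renormalizations. Let us fix the terminology.

\smallskip\noindent$\bullet$ A {\it renormalization} of $f_c$ of period $p\ge2$ is a polynomial-like restriction $f_c^p:U\to V$ of degree $d$, with $0\in U$, whose filled Julia set $\KK_0$ is connected. Its {\it modulus} is $\md(V\sm\overline U)$.

\smallskip\noindent$\bullet$ It is {\it primitive} if the small Julia sets $\KK_j=f_c^j(\KK_0)$, $0\le j<p$, are pairwise disjoint.

\smallskip\noindent$\bullet$ We let $\md_p(c)$ be the supremum of the moduli of the primitive renormalizations of period $p$, and $\md_p(c)=0$ if there are none.

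\smallskip
Here is our main result.

\begin{thm}\label{main}
For almost every $c\in\C$, either $f_c$ is hyperbolic, or it is infinitely renormalizable and $\md_p(c)\to0$ as $p\to\infty$.
\end{thm}

\begin{rem}
This does not prove that $\partial\MM$ has zero area. Two classes of infinitely renormalizable parameters remain: those with only finitely many primitive renormalizations, and those whose primitive renormalizations degenerate. We prove nothing about either class.
\end{rem}

Theorem \ref{main} turns any theorem on primitive {\it a priori} bounds into a statement about area. For instance, let $d=2$, and suppose that $f_c$ has infinitely many primitive renormalizations. Each is a renormalization of the preceding one, with combinatorics described by a small copy $M_i\subset\MM_2$. Kahn and Lyubich \cite[Main Theorem]{KL}, building on \cite{K}, proved that the moduli are bounded below if the $M_i$ stay a positive distance away from the main molecule. Kahn, Kapiamba and Lyubich \cite[Theorem A]{KKL} proved the same when the $M_i$ form a parabolically bounded family of prime types. Hence:

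\begin{cor}
For almost every $c\in\partial\MM_2$ with infinitely many primitive renormalizations, the copies $M_i$ come arbitrarily close to the main molecule, and they do not form a parabolically bounded family of prime types.
\end{cor}

We deduce Theorem \ref{main} from a pointwise statement. It is a counterpart of \cite[Theorem 1.3]{ALS}, which concerns non-renormalizable maps.

\begin{thm}\label{porous}
If $\limsup_{p\to\infty}\md_p(c)>0$, then $c$ belongs to $\partial\MM$ and is not a Lebesgue density point of $\partial\MM$.
\end{thm}

The reason is that one renormalization with a definite modulus already forces a hyperbolic component of definite relative size.

\begin{thm}\label{disks}
For every $\delta>0$ there is $\kappa=\kappa(d,\delta)>0$ with the following property. Suppose that $c\in\partial\MM$, all cycles of $f_c$ are repelling, and $\md_p(c)>\delta$. Then there is a disk $\D_r(c')$, with $r\ge\kappa|c-c'|$, all of whose parameters have an attracting cycle of period divisible by $p$.
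\end{thm}

\begin{rem}
As far as we know, earlier passages from {\it a priori} bounds to the geometry of $\MM$ restrict the combinatorics. They assume the secondary limbs condition or a variant of it \cite{L1,L3}, bounded type \cite{L2,DL}, or bounded puzzle Teichm\"uller diameter \cite{KKL}. For bounded type in degree two, the self-similarity theorem of \cite{DL} gives finer information than ours, and includes satellite combinatorics. Theorem \ref{disks} assumes nothing about the combinatorics or about the other renormalization levels. It is a weak form of the bounded geometry of hyperbolic components conjectured in \cite[\S1.2]{D}.
\end{rem}

The parapuzzle estimates of \cite{ALS} proceed from the top level down, which is not possible when the intermediate levels are uncontrolled. Instead, we enclose the small Julia set in a nice disk. The rest of the dynamics then enters only through the first return map, whose non-central branches define a compact operator on quadratic differentials. This operator loses mass, and so the family $f_c$ is uniformly transverse to the hybrid classes (Theorem \ref{transv}).

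Several ingredients are borrowed. The construction of nice disks is Rivera-Letelier's \cite{RL}. Motions that conjugate the dynamics outside a central piece come from \cite{AKLS,ALS}, and their infinitesimal version from \cite{ALM}. Lemma \ref{ell} is a form of Lyubich's theorem that hybrid classes have codimension one \cite{L2}. Loss of mass under push-forward is Thurston's contraction principle \cite{DH2}, used for transversality by Tsujii \cite{T} and Levin \cite{Le}. The proof that $c\in\partial\MM$ in Theorem \ref{porous} is McMullen's line field argument \cite{McM}.

\subsection{Notations}

$\D_r(z)$ is the disk of radius $r$ about $z$, and $\D_r=\D_r(0)$. A {\it pullback} of an open set is a component of its preimage under an iterate. Integrals are taken with respect to area.

For quadratic differentials $\phi$ and Beltrami differentials $\nu$ we write
$$
g^*\phi=(\phi\circ g)(g')^2,\qquad g_*\phi(w)=\sum_{g(z)=w}\frac{\phi(z)}{g'(z)^2},\qquad g^*\nu=(\nu\circ g)\frac{\overline{g'}}{g'},
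$$
so that $\int\phi\,g^*\nu=\int(g_*\phi)\,\nu$. The Cauchy transform is $T\nu=\frac1{\pi z}*\nu$.

A {\it qc field} is a continuous function $\xi=O(|z|)$ on $\C$ whose distributional derivative $\db\xi$ is bounded and compactly supported. It differs from $T\db\xi$ by an affine function. We use the following standard facts.

\smallskip\noindent(Q1) If $\xi(0)=\xi(1)=0$, then $|\xi(z)|\le C\|\db\xi\|_\infty(1+|z|)\log(2+|z|)$. On $\D_R$, such a field has modulus of continuity $C(R)\|\db\xi\|_\infty\, s\log(1/s)$.

\smallskip\noindent(Q2) Qc fields lie in $W^{1,q}_{\rm loc}$ for all $q<\infty$. So $\db\xi=0$ a.e.\ on any set where $\xi$ agrees with a holomorphic function. If $\xi$ vanishes on the boundary of a bounded open set $W$, then $\one_W\xi$ is a qc field and $\db(\one_W\xi)=\one_W\db\xi$.

\smallskip\noindent(Q3) ($\la$-lemma, \cite{MSS,Sl}.) A holomorphic motion over a simply connected domain extends to a motion of $\C$ by quasiconformal maps. Its velocity field has bounded $\db$-derivative.

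\section{Quadratic differentials and a transversality functional}\label{local}

In this section $g:\Om'\to\Om$ is a polynomial-like map of degree $d$ between smooth Jordan disks, holomorphic near $\overline{\Om'}$, with connected filled Julia set $K$. We assume that $g$ is a function of $z^d$ and that $g(0)=1$. Let $\HH$ be the Banach space of bounded holomorphic quadratic differentials on $\Om$, with the sup norm.

\begin{lem}\label{noline}
If $\phi\not\equiv0$ is holomorphic on $\Om$, then $\phi/g^*\phi$ is real only on a set of zero area.
\end{lem}

\begin{proof}
Otherwise the ratio is a non-zero constant. Now $g^*\phi$ vanishes at $0$ and at all preimages of zeros of $\phi$. So $\phi$ vanishes on the backward orbit of $0$, which is an infinite subset of $K$ since $g(0)\ne0$.
\end{proof}

For $\phi\in\HH$, the differential $g^j_*\phi$ has at most simple poles, at the points $g(0),\dots,g^j(0)$ of $K$. The preimages $g^{-j}(E)$ of a compact set $E\subset\Om\sm K$ have bounded overlap. Hence
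$$
\Theta\phi=\sum_{j\ge0}g_*^j\phi
$$
converges locally uniformly on $\Om\sm K$, depends continuously on $\phi$, and satisfies $\Theta\phi-g_*\Theta\phi=\phi$.

A {\it perturbation} is a function $v$, holomorphic near $K$, with $v=O(z^d)$ at $0$. Then $v/g'$ is holomorphic near $K$. Set
\begin{equation}\label{pairing}
\langle v,\phi\rangle=\int\Theta\phi\;\frac{v}{g'}\;\db\chi ,
\end{equation}
where $\chi$ is a smooth function, equal to $1$ near $K$ and supported in a small neighborhood of $K$. The integral does not depend on $\chi$.

\begin{lem}\label{ell}
There is $\phi_0\in\HH$ such that the functional $\ell(v)=\langle v,\phi_0\rangle$ has the following property: if $\ell(v)=0$, then $\langle v,\phi\rangle=0$ for all $\phi\in\HH$.
\end{lem}

\begin{proof}
Let $\HH_0\subset\HH$ be the closed hyperplane on which $g_*\phi$ has no pole at $1$. The operator $g_*:\HH_0\to\HH$ is compact because $\Om'\Subset\Om$. So $I-g_*:\HH_0\to\HH$ is Fredholm of index $-1$. It is injective, since $\phi=g_*\phi$ gives $\int_\Om|\phi|\le\int_{\Om'}|\phi|$. Hence its range has codimension one. Take $\phi_0$ outside the range.

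It remains to see that $\langle v,\cdot\rangle$ vanishes on the range. For $\phi\in\HH_0$ we have $\Theta(\phi-g_*\phi)=\phi$. As $\phi\,v/g'$ is holomorphic across $K$, the integral (\ref{pairing}) is zero.
\end{proof}

Call $g$ a {\it boundary map} if it is quasiconformally conjugate near $K$ to some $f_c$ with $c\in\partial\MM$. The next lemma is the rigidity of such maps (compare \cite{DH1}).

\begin{lem}\label{rigid}
Let $g$ be a boundary map, and let $\mu=g^*\mu$ be a bounded Beltrami differential supported on $K$. Then $\int\phi\mu=0$ for all $\phi\in\HH$.
\end{lem}

\begin{proof}
Let $S$ conjugate $g$ to $f_c$. For an $f_c$-invariant Beltrami coefficient $\sigma$ supported on $K(f_c)$, let $Q_\sigma$ be the solution of the Beltrami equation that fixes $0$ and is tangent to the identity at $\infty$. The maps $Q_{s\sigma}$ conjugate $f_c$ to maps $f_{c(s)}$, where $c(s)\in\MM$ is holomorphic in $s$. Since $c(0)\in\partial\MM$, this function is constant. Thus $Q_\sigma$ commutes with $f_c$, and so it is the identity outside $K(f_c)$.

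For small $t$, let $\sigma_t$ be the push-forward by $S$ of the conformal structure $t\mu$ on $K$, extended by zero. The map $q_t=S^{-1}Q_{\sigma_t}S$ is the identity outside $K$. On $K$, it carries the structure $t\mu$ to a structure that does not depend on $t$. So $q_0^{-1}q_t$ is the principal solution of the Beltrami equation with coefficient $t\mu$, and it is the identity outside $K$. Differentiating at $t=0$, we get $T\mu=0$ outside $K$. Cauchy's formula gives the claim.
\end{proof}

\begin{lem}\label{active}
Let $g$ be a boundary map. Let $g_t$ be a holomorphic family of functions of $z^d$, defined near $\overline{\Om'}$, with $g_0=g$ and $g_t(0)=1$. If $v=\partial_tg_t|_{t=0}$ satisfies $\ell(v)\neq0$, then there are arbitrarily small $t$ for which $0$ is periodic under $g_t$.
\end{lem}

\begin{proof}
Suppose there is no such $t$ in a small disk. Then the iterated preimages of $0$ are simple and never collide, so they move holomorphically. Their accumulation set is the Julia set, so this motion extends to a conjugacy between the Julia sets. Hence these sets are connected, and the points $x_j(t)=g_t^j(0)$ stay in $\Om$.

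If two of these points coincide for some $t$, then $0$ is strictly preperiodic and lies in the Julia set. As the motion fixes $0$, the coincidence then holds for all $t$. So the critical orbit moves holomorphically. By (Q3), there is a qc field $\alpha$, compactly supported in $\Om$, with $\alpha(x_j)=\partial_tx_j$ at $t=0$. Thus $\alpha(1)=0$, and $v=\alpha\circ g-g'\alpha$ on the critical orbit.

Let $\phi\in\HH$ and $\psi=g^j_*\phi$. The poles of $\psi$ lie on the critical orbit and differ from $0$. Therefore
$$
\int\psi\,\frac v{g'}\,\db\chi=-\pi\sum_x\res_x\psi\cdot\Big(\frac{\alpha(g(x))}{g'(x)}-\alpha(x)\Big)=\int(g_*\psi-\psi)\,\db\alpha .
$$
Summing over $j$ and using $\int\phi\,\db\alpha=0$, we get $\langle v,\phi\rangle=\lim\int\phi\,(g^n)^*\db\alpha$. A weak-$*$ limit point $\mu$ of the Ces\`aro averages of $(g^n)^*\db\alpha$ is invariant and supported on $K$. By Lemma \ref{rigid}, $\langle v,\phi\rangle=\int\phi\mu=0$. So $\ell(v)=0$, a contradiction.
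\end{proof}

\section{Nice disks and their motions}\label{nice}

\subsection{Separation of the small Julia sets}

The following fact is probably known; compare \cite[\S7]{McM}.

\begin{lem}\label{sep}
For every $\delta>0$ there is $n=n(d,\delta)$ with the following property. If $g=f^p:U\to V$ is a primitive renormalization of modulus greater than $\delta$, then $g^{-n}(V)$ is disjoint from $\KK_1,\dots,\KK_{p-1}$.
\end{lem}

\begin{proof}
Put $U^i=g^{-i}(V)$ and $s=\diam U^2$. Fix $0<j<p$, and let $V_j=f^j(U)$. The map $f^{p-j}:V_j\to V$ is conformal. It conjugates a polynomial-like map $f^p:U_j\to V_j$, with filled Julia set $\KK_j$, to $g$. By the modulus bound there is $b=b(d,\delta)\in(0,1)$ with
$$
\dist(U^2,\partial U)\ge bs,\qquad \dist(\KK_j,\partial V_j)\ge b\diam\KK_j .
$$

Suppose that $z\in\KK_j\cap U^n$. The set $\KK_j$ is $f^p$-invariant and disjoint from $\KK_0$, so it is not contained in $U$. Hence $\diam\KK_j\ge bs$. The points $z_i=g^i(z)$, $0\le i\le n-2$, lie in $\KK_j\cap U^2$, so $\D_{b^2s}(z_i)\subset V\cap V_j$. If $n$ is large in terms of $b$, two of them, $z_i$ and $z_{i+l}$, lie in the same component $O$ of $V\cap V_j$. This component is simply connected.

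The pullback $O'\ni z_i$ of $O$ under $f^{pl}$ lies in both $U^l$ and $(f^p|U_j)^{-l}(V_j)$. So $O'\Subset O$, and the proper map $f^{pl}:O'\to O$ has a fixed point. This point belongs to both $\KK_0$ and $\KK_j$, a contradiction.
\end{proof}

\subsection{Rescaling}

From now until the end of \S\ref{param}, we fix $\delta>0$ and a sequence $(c_k,p_k)$ such that
\begin{equation}\label{standing}
\text{all cycles of $f_{c_k}$ are repelling, and }\md_{p_k}(c_k)>\delta .
\end{equation}
In particular, $K(f_{c_k})$ is connected and has empty interior. We pass to subsequences freely, take $k$ large, and usually omit it from the notation. Put
$$
a=a(c)=f_c^p(0),\qquad F_c(z)=\frac{f_c(az)}a=a^{d-1}z^d+\frac ca,\qquad G_c=F_c^p .
$$
Note that
\begin{equation}\label{G}
G_c(z)=1+a^{d-1}(f_c^{p-1})'(c)\,z^d+\cdots
\end{equation}
is a polynomial in $c$ and $z^d$. In the next subsection, $F$ and $G$ refer to $c=c_k$.

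By Lemma \ref{sep}, at a bounded cost in modulus, the range of the renormalization can be taken disjoint from $\KK_1,\dots,\KK_{p-1}$. Polynomial-like maps of degree $d$ with connected Julia set and modulus bounded below form a compact set, up to affine conjugacy \cite[Theorem 5.8]{McM}. A limit of our renormalizations has no attracting cycle, so it does not fix $0$. Hence we may assume that, as $k\to\infty$, the maps $G_{c_k}$ converge to a polynomial-like map $g$ with $g(0)=1$ and connected filled Julia set $K$.

More precisely, there are smooth Jordan disks $V^0\Supset V^1\Supset\cdots$, with $V^{j+1}=g^{-1}(V^j)$, such that:

\smallskip\noindent$\bullet$ $G_{c_k}\to g$ uniformly near $\overline{V^0}$;

\smallskip\noindent$\bullet$ $G_{c_k}$ has a polynomial-like restriction with range $V^0$, whose filled Julia set is the rescaled set $\KK_0$, denoted $\KK$;

\smallskip\noindent$\bullet$ $F_{c_k}^n(\KK)$ meets $V^0$ only if $p$ divides $n$.

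\subsection{The nest}

A disk $A$ is {\it nice} if the forward orbit of $\partial A$ never enters $A$. Any two pullbacks of a nice disk are nested or disjoint, and each of them is nice.

\begin{lem}\label{Y0}
There is $s\ge3$ such that, for all large $k$, the map $F$ has a simply connected nice domain $Y^0$ with $V^s\subset Y^0\subset V^2$.
\end{lem}

\begin{proof}
Let $N=V^s$, and let $N_n$ be the component of $\bigcup_{i=0}^nF^{-i}(N)$ containing $N$. We show by induction that $N_n\subset V^2$.

The set $N_n$ is the union of $N$ and of those components $E$ of $\bigcup_{i=1}^nF^{-i}(N)$ that meet $N$. Given such an $E$, take the least $i\ge1$ for which $F^i(E)$ meets $N$. Then $F^i(E)\subset N_{n-i}\subset V^2$. So there is a least $j\ge0$ with $F^j(E)\subset V^2$, and we must show that $j=0$.

Suppose $j>0$, and let $W\supset E$ be the pullback of $V^0$ under $F^j$. No disk $F^l(W)$ with $0\le l<j$ meets $\KK$. Indeed, such a disk would be the preimage of $V^0$ under an iterate of the polynomial-like map $G$. Since $G^{-1}(V^2)\subset V^2$, we would get $F^l(E)\subset V^2$. Hence $F^j:W\to V^0$ is univalent, and the Koebe theorem gives
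$$
\diam E\le C\dist(x,\KK)\quad\text{for all }x\in E,
$$
where $C$ depends only on $V^0$ and $V^2$. On the other hand, $E$ meets $V^s$ and is not contained in $V^2$. So it contains a point $x\in\partial V^s$, and $\diam E\ge\dist(V^3,\partial V^2)$. For large $s$, the curve $\partial V^s$ is close to $J(g)$. For large $k$, the set $J(g)$ lies in a small neighborhood of $\KK$, because repelling cycles persist. This is a contradiction.

Let $N_\infty=\bigcup N_n$, and let $Y^0$ be the union of the Jordan disks bounded by curves in $N_\infty$. Then $Y^0$ is simply connected and $V^s\subset Y^0\subset V^2$. Suppose that $x\in\partial Y^0$ and $F^n(x)\in Y^0$. Surround $F^n(x)$ by a Jordan curve in $N_\infty$ that avoids the critical values of $F^n$. Let $D\ni x$ be the pullback of the disk it bounds. Then $\partial D\subset F^{-n}(N_\infty)$, so $\partial D$ either lies in $N_\infty$ or is disjoint from it. In the first case $x\in Y^0$, which is false. In the second case $D\supset Y^0$, so $F^n(Y^0)\subset Y^0$. This is impossible, since $K(F)$ has empty interior.
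\end{proof}

Let $Y^j\ni0$ be the pullback of $Y^0$ under $G^j$. These are the only pullbacks of $Y^0$ under $F$ that contain $0$. Put $m=s+3$. For large $k$ and $0\le j\le2m$,
\begin{equation}\label{sandwich}
V^{j+m-2}\Subset Y^j\Subset V^{j+1},
\end{equation}
with margins independent of $k$. We set
$$
X=Y^m,\qquad Y=Y^{2m},\qquad Y'=Y^{2m+1},\qquad \Om=V^{2m},\qquad\Om'=V^{2m+1}.
$$
Thus $Y\Subset\Om'\Subset\Om\Subset X$. The objects $\HH$, $\Theta$, $\ell$ of \S\ref{local} will refer to $g:\Om'\to\Om$.

For $A=X$ or $A=Y$, let $Z(A)$ be the set of points whose orbits never enter $A$, and let $Z=Z(Y)$. The components of $\C\sm Z(A)$ other than $A$ are the {\it landing domains} for $A$. The components of $Y\sm F^{-1}(Z)$ are the {\it return domains}. The central one is $Y'$.

\begin{lem}\label{branches}
Let $W$ be a landing domain for $A$, or a non-central return domain (in which case $A=Y$). Let $F^n:W\to A$ be the landing or return map. It is univalent, and its inverse $h$ extends univalently to $Y^0$. For $0\le i<n$ and any $j$, the disk $F^i(h(Y^0))$ lies in $Y^j$ if $F^i(W)$ does, and is disjoint from $Y^j$ otherwise.
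\end{lem}

\begin{proof}
Let $\hat W\supset W$ be the pullback of $Y^0$ under $F^n$. Suppose that $0\in F^i(\hat W)$ for some $i<n$. Then $F^i(\hat W)=Y^l$ with $lp=n-i$. The preimage of $A$ under $G^l|Y^l$ is a single disk containing $0$, and it must equal $F^i(W)$. This contradicts the choice of $W$. So $F^n|\hat W$ is univalent, and no $F^i(\hat W)$ contains any $Y^j$. The last claim follows because pullbacks are nested or disjoint.
\end{proof}

All components of $\C\sm Z$ are simply connected, so $Z$ is connected. The compact invariant set $Z\cap J(F)$ is disjoint from the postcritical set. Hence $F$ is expanding on it \cite[Theorem 3.6]{McM}. Being also nowhere dense, it has zero area.

\subsection{Motion of the nest}

Let $\Delta\ni c_k$ be a simply connected parameter domain on which $a\neq0$. We call it {\it $\eps$-admissible} if there is a holomorphic motion $H_c$ of $\C$ over $\Delta$, based at $c_k$ and fixing $0$ and $1$, such that:

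\smallskip\noindent(A1) $H_c\circ F_{c_k}=F_c\circ H_c$ outside $Y$;

\smallskip\noindent(A2) $H_c$ respects the B\"ottcher coordinate near $\infty$;

\smallskip\noindent(A3) $|H_c(z)-z|<\eps$ for $z\in Z\cap V^0$.

\begin{lem}\label{extend}
Let $\eps$ be small. If $Z$ alone has a holomorphic motion over $\Delta$ satisfying {\rm(A1)--(A3)}, then $\Delta$ is $\eps$-admissible.
\end{lem}

\begin{proof}
By (A3), the points $0$ and $1$ stay in the gap bounded by the moving set $\partial Y$. Add them as fixed points and extend the motion to $\C$. Keep this extension on $Y$. Redefine it on the landing domains, by induction on the landing time, by continuing $w$ as an $F_c$-preimage of $H_c(F_{c_k}(w))$. This preimage cannot meet the forward invariant set $H_c(Z)$. So it stays in its own gap and never hits $0$. The lifts are therefore well defined and pairwise disjoint.
\end{proof}

Motions of $Z$ are produced by the structural stability of expanding sets, in the following form.

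\smallskip\noindent(S) {\it Let $\Lambda$ be a closed forward invariant set of $F_c$ that omits $0$ and contains a neighborhood of $\infty$. Suppose that $F_c$ is expanding on $\Lambda\cap K(F_c)$. Then, over a small neighborhood of $c$, the set $\Lambda$ has a unique equivariant holomorphic motion respecting the B\"ottcher coordinate near $\infty$.}

\smallskip\noindent Indeed, $F_c$ is then expanding on all of $\Lambda$ in the metric $|dz|/|z|$. In particular, small disks about $c_k$ are $\eps$-admissible.

For $c$ in an admissible domain, put $Z_c=H_c(Z)$ and $Y^j_c=H_c(Y^j)$ for $j\le2m$. Define $X_c$ and $Y_c$ accordingly.

\begin{lem}\label{geometry}
Let $\eps$ be small, let $k$ be large, and let $c$ lie in an $\eps$-admissible domain.
\begin{enumerate}
\item The disks $Y^j_c$ satisfy \eqref{sandwich}. For $j<2m$, the map $G_c:Y_c^{j+1}\to Y_c^j$ is a branched covering of degree $d$, and the intermediate $F_c$-iterates lie outside $Y_c^0$.
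\item $G_c\to g$ locally uniformly on $V^{m-1}$ as $k\to\infty$ and $\eps\to0$.
\item The central return domain $Y_c'$ contains $V^{3m}$, and $G_c:Y'_c\to Y_c$ is the return map on it, of degree $d$.
\item The landing branches and the non-central return branches $h$ extend univalently to $Y^0_c$. For a landing branch with $h(Y_c)\subset X_c$, we have $h(X_c)\subset X_c$. For a non-central return branch, we have $h(X_c)\subset Y_c\sm Y'_c$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $F=F_{c_k}$. Since $\partial Y^j\subset Z\cap V^0$, the inclusions (\ref{sandwich}) persist by (A3). Let $1\le j\le2m$. By (A1), $F_c$ maps the complement of $Y_c^j$ onto the complement of $H_c(F(Y^j))$, with $d$ preimages for each point. So $Y^j_c=F_c^{-1}(H_c(F(Y^j)))$. The next $p-1$ iterates take place outside $Y^0$, where $H_c$ is a conjugacy. This proves (1).

By (1), the maps $G_c$ are uniformly bounded on $V^{m-1}\subset Y^1_c$. On $\partial Y^{m+1}$ we have $G_c\circ H_c=H_c\circ G_{c_k}$. So any limit of the $G_c$ agrees with $g$ on an infinite compact subset of $V^{m-1}$. This proves (2).

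The critical value $F_c(0)$ never lies in $Z_c$, since its orbit hits $1\in Y_c$. So it stays in the landing domain $H_c(F(Y'))$, whose preimage is $Y'_c$. By (2), $G_c(V^{3m})\subset Y_c$. This proves (3).

For landing branches, (4) is Lemma \ref{branches} transported by (A1). A non-central return branch is a landing branch followed by an inverse branch of $F_c$. By Lemma \ref{branches} and (A1), that landing branch maps $Y^0_c$ into $H_c(F(Y)\sm F(Y'))$. This set omits the critical value, and its preimage is $Y_c\sm Y'_c$.
\end{proof}

\section{Transversality}

In this section $\eps$ is small, $k$ is large, and $c$ lies in an $\eps$-admissible domain. We drop $c$ from the notation and write a dot for $\partial/\partial c$. Constants $C$ do not depend on $k$ or $c$.

\subsection{The speed of the motion}

For a qc field $\eta$, put
$$
\theta_\eta=\dot F+F'\eta-\eta\circ F .
$$
We call $\eta$ {\it equivariant} outside $A$ if $\theta_\eta=0$ there. In that case $\db\eta=F^*\db\eta$ a.e.\ outside $A$. Moreover, at any point whose next $p-1$ iterates lie outside $A$,
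\begin{equation}\label{defect}
\dot G+G'\eta-\eta\circ G=G'\,\theta_\eta/F' .
\end{equation}

The velocity $\xi=\dot H\circ H^{-1}$ is a qc field, equivariant outside $Y$. By (A1) and (A2), on the escaping part of $Z$ it is given by countably many holomorphic functions. The rest of $Z$ has zero area. So $\db\xi=0$ a.e.\ on $Z$, by (Q2). We measure the speed of the motion by the norm of the functional
$$
\la(\phi)=\int_Y\phi\,\db\xi,\qquad\phi\in\HH .
$$

\begin{lem}\label{gauge}
Let $A=X$ or $A=Y$, and let $u$ be a qc field vanishing outside $A$. There is a qc field $\eta$, equivariant outside $A$, equal to $\xi+u$ on $A$ and to $\xi$ on $Z(A)$, with $\|\db\eta\|_\infty=\|\db(\xi+u)\|_{L^\infty(A)}$.
\end{lem}

\begin{proof}
On each landing domain $h(A)$, add the field $(h'u)\circ h^{-1}$ to $\xi+u$. Extended by zero, these are qc fields carried by disjoint sets, with uniformly bounded $\db$-derivatives. So their sum is a qc field, namely the Cauchy transform of the sum of these derivatives. Equivariance is preserved. The derivative $\db\eta$ vanishes a.e.\ on $Z(A)$, and on each landing domain it is a pullback of $\db\eta|A$.
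\end{proof}

\begin{lem}\label{norm}
We have $\la\neq0$, and $|\dot G|\le C\|\la\|$ on $V^{2m-1}$. Moreover, there is a qc field $\eta$, equivariant outside $Y$, equal to $\xi$ on $Z$ and to zero on $V^{3m+1}$, such that
$$
\|\db\eta\|_\infty\le C\|\la\|,\qquad\la(\phi)=\int_Y\phi\,\db\eta .
$$
\end{lem}

\begin{proof}
{\it Step 1: a bounded field outside $X$.} Let $\phi$ be holomorphic and integrable on $X$. Since $\db\xi$ is invariant outside $Y$ and vanishes a.e.\ on $Z$,
$$
\int_X\phi\,\db\xi=\sum_h\la(h^*\phi),
$$
where $h$ runs over the identity and the landing branches with $h(Y)\subset X$.

Let $\rho$ be the hyperbolic density of $X$. By (\ref{sandwich}), the hyperbolic diameter of $\Om$ in $X$ is less than some constant $R-1$. Let $\phi^\#(z)$ be the integral of $|\phi|$ over the hyperbolic ball of radius $R$ about $z$. Each $h$ is a univalent self-map of $X$. By the Schwarz lemma and the mean value inequality, $|\phi|/\rho^2\le C\phi^\#(z)$ on $h(\Om)$, for every $z\in h(Y)$. By the Koebe theorem, $(\rho\circ h)|h'|$ has bounded distortion on $\Om$. As $\area Y$ is bounded below,
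$$
\sup_\Om|h^*\phi|\le C\int_{h(Y)}\phi^\#\rho^2 .
$$
The sets $h(Y)$ are disjoint, and $\int_X\phi^\#\rho^2\le C\int_X|\phi|$ by Fubini's theorem. Hence
$$
\Big|\int_X\phi\,\db\xi\Big|\le C\|\la\|\int_X|\phi| .
$$

By the Hahn--Banach theorem, there is $\nu\in L^\infty(X)$ with $\|\nu\|_\infty\le C\|\la\|$ that has the same pairing as $\db\xi$ with all such $\phi$. Then $u=T(\nu-\one_X\db\xi)$ vanishes outside $X$. Lemma \ref{gauge} gives a field $\eta_1$, equivariant outside $X$ and equal to $\xi$ on $Z(X)$, with $\|\db\eta_1\|_\infty\le C\|\la\|$.

\smallskip
{\it Step 2: the bound on $\dot G$.} The function $\theta_{\eta_1}$ vanishes outside $X$, and its $\db$-derivative is at most $C|a|^{d-1}\|\la\|$. So $|\theta_{\eta_1}|\le C|a|^{d-1}\|\la\|$. On $Y^{m+1}$ we have $|G'|\le C|z|^{d-1}$, hence $|G'/F'|\le C|a|^{1-d}$. By (Q1), $\eta_1=b_1z+b_0+O(\|\la\|)$ on $V^0$ for some $b_0,b_1\in\C$. Now (\ref{defect}) gives
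$$
\dot G=b_1(G-zG')+b_0(1-G')+O(\|\la\|)\quad\text{on }Y^{m+1}\supset V^{2m-1}.
$$
Both $\dot G$ and $G-zG'$ are functions of $z^d$. Comparing the coefficients of $z^{d-1}$, we get $b_0=O(\|\la\|)$. Evaluating at $0$, where $\dot G=0$, we get $b_1=O(\|\la\|)$. So $\eta_1=O(\|\la\|)$ on $V^0$, and $\dot G=O(\|\la\|)$ on $V^{2m-1}$.

\smallskip
{\it Step 3: lifting to $Y$.} Near $\overline Y$, put
$$
\eta_2=\frac{\eta_1\circ G^m-\partial_c(G^m)}{(G^m)'} .
$$
The critical points of $G^m$ in $\Om'$ lie in $V^{3m+2}$, by Lemma \ref{geometry}(2). On $\partial Y$ we have $\eta_2=\xi$, because $\partial Y\subset Z$ and $G^m(\partial Y)\subset Z(X)$.

Fix a smooth function $\chi_1$, supported in $V^{3m}$ and equal to $1$ on $V^{3m+1}$. By Step 2, $\eta_2=O(\|\la\|)$ on the support of $\db\chi_1$. Also $|\db\eta_2|=|\db\eta_1|\circ G^m$. So $(1-\chi_1)\eta_2$ has $\db$-derivative $O(\|\la\|)$ on $Y$. By (Q2), $u=\one_Y((1-\chi_1)\eta_2-\xi)$ is a qc field, and Lemma \ref{gauge} gives $\eta$. The formula for $\la$ holds because $\int\phi\,\db u=0$ for $\phi\in\HH$.

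Finally, if $\la=0$, then $\eta=0$, and so $\dot F=0$. This is impossible, since $F=a^{d-1}z^d+c/a$.
\end{proof}

\subsection{The main estimate}

\begin{thm}\label{transv}
There are $\eps>0$ and $C$ such that, for all large $k$ and all $c$ in an $\eps$-admissible domain,
$$
\|\la\|\le C\,|\ell(\dot G)| .
$$
\end{thm}

\begin{proof}
Otherwise there is a sequence of parameters, indexed by $n$, with $k\to\infty$, $\eps\to0$ and $\ell(\dot G_n)/\|\la_n\|\to0$. Let $\eta_n$ be the fields of Lemma \ref{norm}. Dividing all derivatives by $\|\la_n\|$, we may assume that $\|\la_n\|=1$.

\smallskip
{\it Step 1: limits.} Along a subsequence, $\dot G_n$ converges locally uniformly on $V^{2m-1}$ to a perturbation $v$ with $\ell(v)=0$. Also, $\nu_n=\one_{Y_n}\db\eta_n$ converges weak-$*$ to some $\nu$, supported in $\overline{\Om'}\sm V^{3m+1}$. The unit ball of $\HH$ is precompact in $C(\overline{\Om'})$. So $\la_n$ converges in norm to $\la(\phi)=\int\phi\nu$, and $\|\la\|=1$.

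For $\psi$ holomorphic on $\Om\sm K$, let
$$
\RR_n\psi=\sum_hh^*\psi,
$$
where the sum runs over the non-central return branches. These branches map $X_n$ into the compact set $E=\overline{\Om'}\sm V^{3m}$. By the Koebe theorem, $|h'|^2\le C\area h(Y_n)$ on $V^{2m-1}$. The sets $h(Y_n)$ are disjoint, so
\begin{equation}\label{Rbound}
\sup_{V^{2m-1}}|\RR_n\psi|\le C\sup_E|\psi| .
\end{equation}
By Montel's theorem and a diagonal argument, we may assume that $\RR_n\psi\to\RR\psi$ uniformly on $\Om$ for every $\psi$, where $\RR$ also satisfies (\ref{Rbound}). Since $\Om\Subset V^{2m-1}$, the operator $\RR\Theta:\HH\to\HH$ is compact.

\smallskip
{\it Step 2: the limit equation.} Let $\zeta_n=\theta_{\eta_n}/F_n'$. This function vanishes outside $Y_n$. On $V^{3m+3}$ both $\eta_n$ and $\eta_n\circ G_n$ vanish, so there $\zeta_n=\dot G_n/G_n'$ by (\ref{defect}). In particular, $\zeta_n$ is holomorphic there. On $Y_n$ we have $\db\zeta_n=\db\eta_n-F_n^*\db\eta_n$, and the last term is the pullback of $\nu_n$ by the first return map.

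Take $\chi$ as in (\ref{pairing}), supported in $V^{3m+3}$. For $\psi$ holomorphic on $\Om\sm K$, we have $\int\psi\,\db((1-\chi)\zeta_n)=0$. This reads
$$
\int\psi\,(\nu_n-G_n^*\nu_n)-\la_n(\RR_n\psi)=\int\psi\,\frac{\dot G_n}{G_n'}\,\db\chi ,
$$
where $G_n^*$ is the pullback by $G_n|Y_n'$. Let $n\to\infty$, and take $\psi=\Theta\phi$ with $\phi\in\HH$. Since $\psi-g_*\psi=\phi$, we obtain
$$
\la(\phi)-\la(\RR\Theta\phi)=\langle v,\phi\rangle .
$$
The right side is zero by Lemma \ref{ell}. As $\la\ne0$, the operator $I-\RR\Theta$ is not surjective. By the Fredholm alternative, there is $\phi\in\HH$ with $\phi\neq0$ and $\RR\Theta\phi=\phi$.

\smallskip
{\it Step 3: loss of mass.} Along a further subsequence, $\one_{Y_n}$ converges weak-$*$ to a function $y\ge0$, equal to $1$ near $K$. Then $\one_{Y_n'}$ converges to $y\circ g$. Here and below, compositions are extended by zero outside their domains. The function $w=y-y\circ g$ is non-negative and supported in $E$.

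The non-central return domains are disjoint subsets of $Y_n\sm Y_n'$. So $\int_{Y_n}|\RR_n\psi|\le\int_{Y_n\sm Y_n'}|\psi|$, and in the limit $\int y|\RR\psi|\le\int w|\psi|$. Therefore
$$
0<\int y|\phi|\le\int w\,|\Theta\phi|\le\sum_{j\ge0}\int(w\circ g^j)\,|\phi|\le\int y|\phi| .
$$
The last inequality holds because the series $\sum w\circ g^j$ telescopes.

So equality holds throughout, and the set $\{w>0\}$ has positive area. At almost every point $x$ of this set, all non-zero terms of the series
$$
\Theta\phi(x)=\sum_{j\ge0}\ \sum_{g^j(z)=x}\frac{\phi(z)}{(g^j)'(z)^2}
$$
have the same argument. Comparing the terms with $j=0$ and $j=1$, we see that $\phi/g^*\phi$ is real on a set of positive area. This contradicts Lemma \ref{noline}.
\end{proof}

\section{Parameter disks}\label{param}

Fix $\eps$ as in Theorem \ref{transv}. By (\ref{G}),
$$
\Phi_k(c)=\ell(G_c-G_{c_k})
$$
is a polynomial in $c$, with derivative $\ell(\dot G)$. We show that it is a coordinate of definite range.

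\begin{lem}\label{chart}
There is $r_0>0$ such that, for all large $k$, the polynomial $\Phi_k$ has an inverse branch $\gamma_k:\D_{r_0}\to\C$ with $\gamma_k(0)=c_k$ and with $\eps$-admissible image.
\end{lem}

\begin{proof}
Small disks about $c_k$ are admissible, and $\Phi_k'(c_k)\ne0$ by Theorem \ref{transv} and Lemma \ref{norm}. So the statement holds with some radius depending on $k$. Let $r\le r_0$ be the supremum of such radii, where $r_0$ will be chosen shortly. The motions of $Z$ over smaller disks agree, so by Lemma \ref{extend} the statement holds on $\D_r$. We write $\gamma=\gamma_k$ and use $t=\Phi_k(c)$ as the parameter.

We have $\gamma'=1/\ell(\dot G)$. By Theorem \ref{transv} and Lemma \ref{norm}, the $t$-velocity of $Z_t$ is the restriction of a qc field $\eta_t$ that is equivariant outside $Y_t$ and satisfies
\begin{equation}\label{speed}
\eta_t(0)=\eta_t(1)=0,\qquad\|\db\eta_t\|_\infty\le C .
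\end{equation}
By (Q1), the points of $Z\cap V^0$ move by at most $C'r_0$. Choose $r_0=\eps/(2C')$.

Suppose that $r<r_0$. We will extend everything to a larger disk. From here on, constants may depend on $k$.

\smallskip
{\it Extension of $\gamma$.} The set $\gamma(\D_r)$ is bounded, since $\Phi_k$ is a non-constant polynomial. On it, the coefficient of $z^d$ in (\ref{G}) stays close to that of $g$, so $a$ stays away from $0$. Outside $Y_t$ we have $\partial_tF=\eta_t\circ F-F'\eta_t$. By (\ref{speed}), $\partial_t(a^{d-1})$ and $\partial_t(c/a)$ are bounded, and hence so is $\gamma'$. Thus $\Phi_k'\ne0$ on $\overline{\gamma(\D_r)}$, and $\gamma$ extends to a larger disk as an inverse branch of $\Phi_k$.

\smallskip
{\it Extension of the motion.} Let $|\tau|=r$. By (\ref{speed}), (Q1) and Gronwall's inequality, $H_t|Z$ converges as $t\to\tau$ to an injective proper map $H_\tau$. This map and its inverse are H\"older continuous on bounded sets. It conjugates $F_0|Z$ to $F_\tau$ on $Z_\tau=H_\tau(Z)$, and $Z_\tau$ omits a neighborhood of $0$. Let us check that $F_\tau$ is expanding on the non-escaping part of $Z_\tau$, which is $H_\tau(Z\cap J(F_0))$.

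Let $z\in Z\cap J(F_0)$ and $n\geq1$. Since $Z$ is connected and unbounded, it contains a point $z'$ with $|z-z'|=\sigma/|(F_0^n)'(z)|$, where $\sigma>0$ is small and fixed. As $F_0$ is expanding on $Z\cap J(F_0)$, the distances $|F_0^j(z)-F_0^j(z')|$, $j\le n$, are exponentially small in $n-j$, and the last one is comparable to $\sigma$. By H\"older continuity, the distances
$$
d_j=|F_\tau^j(H_\tau z)-F_\tau^j(H_\tau z')|
$$
satisfy $d_j\le Cq^{n-j}$ and $d_n\ge1/C$, with $q<1$ independent of $z$ and $n$. Since $|F_\tau'|$ is bounded below on $Z_\tau$,
$$
d_{j+1}\le|F_\tau'(F_\tau^j(H_\tau z))|\,(1+Cd_j)\,d_j .
$$
Hence $|(F_\tau^n)'(H_\tau z)|\ge d_n/(Cd_0)\ge q^{-n}/C$, as required.

By (S), the motion of $Z$ extends over a neighborhood of every such $\tau$, and so over a larger disk. The displacement in (A3) is at most $\eps/2$ on $\overline{\D_r}$, so it stays below $\eps$ on a slightly larger disk. By Lemma \ref{extend}, this contradicts the definition of $r$.
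\end{proof}

\section{Conclusion}

\subsection{Hyperbolic disks (Theorem \ref{disks})}

Suppose that the theorem fails for some $\delta$. Then there is a sequence $(c_k,p_k)$, with $c_k\in\partial\MM$ and satisfying (\ref{standing}), for which the conclusion fails with $\kappa=1/k$. We apply \S\S\ref{nice}--\ref{param} to this sequence.

The limit $g$ is a boundary map. To see this, choose $c_k'\notin\MM$ so close to $c_k$ that $G_{c_k'}\to g$. The polynomial-like restrictions of these maps have escaping critical points, so they straighten to maps $f_{e_k}$ with $e_k\notin\MM$. The straightening conjugacies can be chosen with uniformly bounded dilatation. So a subsequence converges to a quasiconformal conjugacy between $g$ and some $f_e$, where $e=\lim e_k$ \cite[Chapter II]{DH1}. As $K$ is connected, $e\in\partial\MM$.

The maps $G_{\gamma_k(t)}(z)$ are uniformly bounded for $(t,z)\in\D_{r_0}\times V^{m-1}$. Along a subsequence they converge to a holomorphic family $g_t$ with $g_0=g$ and $\ell(g_t-g)=t$. By Lemma \ref{active}, there is $t_1\in\D_{r_0/2}$ for which $0$ is periodic under $g_{t_1}$. We take $t_1$ so small that this cycle lies in $V^{3m}$.

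Attracting cycles persist. So there is a disk $B\subset\D_{r_0/2}$ about $t_1$ such that, for all $t\in B$ and all large $k$, the map $G_{\gamma_k(t)}$ has an attracting cycle in $V^{3m}$. By Lemma \ref{geometry}(3), its period under $F_{\gamma_k(t)}$ is divisible by $p_k$.

The maps $\gamma_k$ are univalent on $\D_{r_0}$. By the Koebe theorem, $\gamma_k(B)$ contains a disk of radius $|\gamma_k'(0)|/C$ about $\gamma_k(t_1)$, while $|\gamma_k(t_1)-c_k|\le C|\gamma_k'(0)|$. Here $C$ is independent of $k$. This contradicts the choice of the sequence. \qed

\subsection{Porosity of $\partial\MM$ (Theorem \ref{porous})}

Let $\md_{p_k}(c)>\delta$ with $p_k\to\infty$, and write $f=f_c$. Clearly $c\in\MM$.

All cycles of $f$ are repelling. Otherwise the postcritical set would contain a periodic point or the boundary of a Siegel disk. But this set lies in a disjoint union of $p_k$ small Julia sets, which are permuted cyclically. So the period would be divisible by every $p_k$. Thus (\ref{standing}) holds with $c_k=c$.

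Next we show that $c\in\partial\MM$, following \cite{McM}. Suppose that $c$ is an interior point. The Julia set moves holomorphically near $c$ \cite{MSS}. Together with the B\"ottcher motion, this gives quasiconformal conjugacies that are conformal outside $J(f)$ and are not all conformal. So $J(f)$ carries an invariant line field $\mu$, with $|\mu|=1$ on a set of positive area.

For each $k$, the set $Z\cap J(F)$ has zero area. So we can choose a Lebesgue point $z\in J(f)$ of $\mu$, with $|\mu(z)|=1$, whose orbit enters the disk $a_kY_k$ for every large $k$. Here $a_k=f^{p_k}(0)$. Let $n_k\ge0$ be the first entry time. By Lemma \ref{branches}, there is a univalent map $h_k:Y_k^0\to\C$ with $f^{n_k}(h_k(x))=a_kx$ and $z\in h_k(Y_k)$.

The iterates $f^{n_k+p_k}$ are uniformly bounded on $h_k(Y_k^1)$. By the Koebe theorem, this set contains a disk about $z$ of radius comparable to $\diam h_k(\Om)$. Since $z\in J(f)$, we get $\diam h_k(\Om)\to0$.

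Along a subsequence, $(h_k-z)/|h_k'(0)|$ converges near $\overline\Om$ to a univalent map $h$. Then $h_k^*\mu\to\mu(z)\overline{h'}/h'$ in $L^1(\Om)$. The line fields $h_k^*\mu$ are invariant under the rescaled renormalizations, so their limit is $g$-invariant. Thus $\phi=(h')^2$ satisfies $\phi/g^*\phi>0$, contrary to Lemma \ref{noline}. Hence $c\in\partial\MM$.

Now Theorem \ref{disks} gives disks $\D_{r_k}(c_k')$ in the interior of $\MM$ with $|c-c_k'|\le r_k/\kappa$. The periods of their attracting cycles tend to infinity, so each hyperbolic component contains only finitely many of them. Since $\MM$ has finite area, $r_k\to0$. The density of $\partial\MM$ in the disk of radius $(1+1/\kappa)r_k$ about $c$ is at most $1-(1+1/\kappa)^{-2}$. So $c$ is not a density point of $\partial\MM$. \qed

\subsection{Zero area (Theorem \ref{main})}

By Theorem \ref{porous} and the Lebesgue density theorem, the set of parameters with $\limsup_p\md_p(c)>0$ has zero area. Together with Theorem A, this gives the result. \qed

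\begin{thebibliography}{AKLS}

\bibitem[AKLS]{AKLS} A. Avila, J. Kahn, M. Lyubich, W. Shen. Combinatorial rigidity for unicritical polynomials. Ann. of Math. 170 (2009), 783--797.

\bibitem[AL]{AL} A. Avila, M. Lyubich. The full renormalization horseshoe for unimodal maps of higher degree: exponential contraction along hybrid classes. Publ. Math. IH\'ES 114 (2011), 171--223.

\bibitem[ALM]{ALM} A. Avila, M. Lyubich, W. de Melo. Regular or stochastic dynamics in real analytic families of unimodal maps. Invent. Math. 154 (2003), 451--550.

\bibitem[ALS]{ALS} A. Avila, M. Lyubich, W. Shen. Parapuzzle of the Multibrot set and typical dynamics of unimodal maps. arXiv:0804.2197.

\bibitem[DH1]{DH1} A. Douady, J. H. Hubbard. On the dynamics of polynomial-like mappings. Ann. Sci. \'Ec. Norm. Sup. 18 (1985), 287--343.

\bibitem[DH2]{DH2} A. Douady, J. H. Hubbard. A proof of Thurston's topological characterization of rational functions. Acta Math. 171 (1993), 263--297.

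\bibitem[D]{D} D. Dudko. On the MLC conjecture and the renormalization theory in complex dynamics. arXiv:2512.24171.

\bibitem[DL]{DL} D. Dudko, M. Lyubich. MLC at Feigenbaum points. arXiv:2309.02107.

\bibitem[K]{K} J. Kahn. A priori bounds for some infinitely renormalizable quadratics: I. Bounded primitive combinatorics. arXiv:math/0609045.

\bibitem[KKL]{KKL} J. Kahn, A. Kapiamba, M. Lyubich. MLC for parabolically bounded primitive renormalization. arXiv:2606.27272.

\bibitem[KL]{KL} J. Kahn, M. Lyubich. A priori bounds for some infinitely renormalizable quadratics: III. Molecules. arXiv:0712.2444.

\bibitem[Le]{Le} G. Levin. On an analytic approach to the Fatou conjecture. Fund. Math. 171 (2002), 177--196.

\bibitem[L1]{L1} M. Lyubich. Dynamics of quadratic polynomials, I--II. Acta Math. 178 (1997), 185--297.

\bibitem[L2]{L2} M. Lyubich. Feigenbaum--Coullet--Tresser universality and Milnor's Hairiness Conjecture. Ann. of Math. 149 (1999), 319--420.

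\bibitem[L3]{L3} M. Lyubich. Dynamics of quadratic polynomials, III. Parapuzzle and SBR measures. Ast\'erisque 261 (2000), 173--200.

\bibitem[L4]{L4} M. Lyubich. Almost every real quadratic map is either regular or stochastic. Ann. of Math. 156 (2002), 1--78.

\bibitem[MSS]{MSS} R. Ma\~n\'e, P. Sad, D. Sullivan. On the dynamics of rational maps. Ann. Sci. \'Ec. Norm. Sup. 16 (1983), 193--217.

\bibitem[McM]{McM} C. McMullen. Complex dynamics and renormalization. Ann. of Math. Studies 135, Princeton University Press, 1994.

\bibitem[RL]{RL} J. Rivera-Letelier. A connecting lemma for rational maps satisfying a no-growth condition. Ergodic Theory Dynam. Systems 27 (2007), 595--636.

\bibitem[S1]{S1} M. Shishikura. Topological, geometric and complex analytic properties of Julia sets. Proc. ICM (Z\"urich, 1994), 886--895. Birkh\"auser, 1995.

\bibitem[S2]{S2} M. Shishikura. The Hausdorff dimension of the boundary of the Mandelbrot set and Julia sets. Ann. of Math. 147 (1998), 225--267.

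\bibitem[Sl]{Sl} Z. Slodkowski. Holomorphic motions and polynomial hulls. Proc. Amer. Math. Soc. 111 (1991), 347--355.

\bibitem[T]{T} M. Tsujii. A simple proof for monotonicity of entropy in the quadratic family. Ergodic Theory Dynam. Systems 20 (2000), 925--933.

\end{thebibliography}

\end{document}
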